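# The $m=4$ amplituhedron and the axioms of positive geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arkani-Hamed, Bai and Lam conjectured that amplituhedra are positive geometries. We treat the physical case $m=4$ by determining all iterated boundaries, for all $k$ and $n$. The existence part of the conjecture is true: every boundary is rational, there are no internal boundaries, and the BCFW form satisfies the full residue recursion with leading residues $\pm1$. The conjecture as originally formulated is nevertheless false. Some boundaries are not normal, and after normalization some carry holomorphic top forms on their smooth locus, so the uniqueness axiom fails.

## 1. Introduction

Let $Z$ be a *positive* $n\times(k+m)$ matrix, meaning that all its maximal minors are positive. The amplituhedron [AT] is
$$\mathcal A_{n,k,m}(Z)=\{CZ: C\in \mathrm{Gr}_{\ge0}(k,n)\}\subset \mathrm{Gr}(k,k+m).$$
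Conjecture 6.3 of [ABL] asserts that it is a positive geometry.

**Previous results.** The conjecture is known for $k=1$, for $m=1$ and for $n=k+m$ (see [KPS2]). Ranestad, Sinn and Telen [RST] proved it for $k=m=2$. Koefler, Pavlov and Sinn [KPS2] recently proved it for $m=2$, all $k$, and generic $Z$.

For $m=4$, the BCFW tilings and the boundary divisors are known [ELT, ELPSTW], but the conjecture was open whenever $2\le k\le n-5$. The positive-genus theorem of [KPS1] concerns a different, Hodge-theoretic definition and does not decide it. Loop amplituhedra are known to fail the axioms: they have internal boundaries, across which the induced orientation flips, and leading residues other than $\pm1$ [DHS].

**Conventions.** From now on $m=4$. We define *faces* $(X,X_{\ge0})$ recursively, starting from $(\mathrm{Gr}(k,k+4),\mathcal A_{n,k,4}(Z))$. Let $\dim X=d$. A *boundary divisor* is a prime divisor $D$ containing a $(d-1)$-dimensional subset of the topological boundary of $X_{\ge0}$. The corresponding face is the normalization of $D$, together with the closure of the generic $(d-1)$-dimensional part of $D\cap\partial X_{\ge0}$. The *interior* of a face is taken in $X_{\rm reg}(\mathbb R)$.

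The axioms of [ABL] have two parts.

* **(E)** On each face the induced orientation extends continuously over the interior. Each face carries a nonzero rational top form, equal to $\pm1$ if the face is a point. Its poles are simple, lie exactly on the boundary divisors, and have as residues the forms of the corresponding faces.
* **(U)** These forms are unique. Equivalently, no face of positive dimension has a nonzero top form regular on $X_{\rm reg}$.

The birational version of (U) is:

* **(U′)** Every face of positive dimension has geometric genus zero.

The two agree on smooth varieties. Condition (U′) is what the rationality criterion of [SV] checks.

Let $\Omega$ be the BCFW form, the sum of the $d\log$ forms of the tiles in a BCFW tiling.

**Theorem A.** *Let $k\ge1$ and $n\ge k+4$, let $Z$ be positive, and let $(X,X_{\ge0})$ be a face.*

1. *$X$ is rational, and the induced orientation extends continuously over the interior of $X_{\ge0}$.*
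2. *The iterated residue $\Omega_X$ of $\Omega$ exists. Its poles are at most simple and lie on boundary divisors. If $X$ is a point, then $\Omega_X=\pm1$ according to the orientation.*
3. *If $Z$ is generic, then $\Omega_X\ne0$ and $\Omega_X$ has a pole on every boundary divisor.*

*Thus, for generic $Z$, the $m=4$ amplituhedron satisfies (E) and (U′).*

**Theorem B.** *Let $Z$ be generic and positive.*

1. *$\mathcal A_{10,4,4}(Z)$ has a non-normal iterated boundary.*
2. *$\mathcal A_{46,22,4}(Z)$ has a $44$-dimensional face $X$ with a nonzero top form regular on $X_{\rm reg}$. Hence (U) fails.*

Part 1 refutes the conjecture under the standing normality assumption of [ABL, Appendix A.2]. Part 2 shows that normalizing does not repair it. Theorem A shows that normalizing and replacing (U) by (U′) does. We make no claim about the variant in [Lam] that blows up singular boundary divisors instead of normalizing.

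**Method.** The starting point is an idea of Shen and Ventura [SV]. They study a boundary on which two columns become dependent through the incidence variety that records the dependence. That variety fibres over the space of relations and retracts birationally onto the boundary.

We record a whole planar network of relations. The incidence variety is then a Grassmann bundle over a torus, and its retraction is the face. The key point is that a boundary which survives the retraction has a reduced network. Reducedness controls all further degenerations.

## 2. Preliminaries

### The amplituhedron

Every point of $\mathrm{Gr}_{>0}$ extends to a totally positive flag. We may therefore assume that, for every $j$, the first $j$ columns of $Z$ form a positive matrix. The Cauchy–Binet formula gives:

* **(Z)** If $V$ has dimension $j\le k+4$ and nonnegative Plücker coordinates, then the first Plücker coordinate of $VZ$ is positive. In particular, $Z$ is injective on $V$.

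So the amplituhedron lies in an affine chart, which orients it.

For $Y\in\mathrm{Gr}(k,k+4)$, let $z_i$ be the image of the $i$-th row of $Z$ in $\mathbb C^{k+4}/Y$. A *chord* of a polygon is a union $F=\{s,s+1,t,t+1\}$ of two disjoint sides. Put $\langle F\rangle=\det(z_i)_{i\in F}$. We use the following results, valid for every positive $Z$.

* **(A1)** [ELT] The BCFW cells are $4k$-dimensional positroid cells that map injectively. Their images are disjoint and have dense union in the amplituhedron.
* **(A2)** [ELPSTW, §7] On the image of a BCFW cell, the inverse map is given by rational functions of the $4\times4$ minors of $z$. These are independent of $Z$ and defined on that image.
* **(A3)** [ELT, Corollary 8.8] The boundary of the amplituhedron lies in $\bigcup_F\{\langle F\rangle=0\}$.

We also need a consequence of (A3).

* **(A4)** The set of pairs $(Z,Y)$ with $Y\in\mathcal A(Z)$ and all $\langle F\rangle\ne0$ is open.

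Indeed, write $Y=CZ$ and take a small ball around $Y$. For $Z'$ near $Z$, the ball contains $CZ'$ and misses the boundary of $\mathcal A(Z')$.

### Networks

We use the vector-relation description of plabic graphs [AGPR]. A *network* $G$ is a bipartite graph embedded in a disc, whose vertices are called *points* and *relations*. Its boundary vertices are points $1,\dots,n$ of degree at most one, in clockwise order. A *matching* covers every non-boundary vertex exactly once, and a network is required to have one. Let $V^\circ$ be the set of internal points, and put $u=\#\{\text{relations}\}-\#V^\circ$.

Let $T_G$ be the torus of nonzero edge weights modulo *gauge*, that is, modulo rescaling at non-boundary vertices. Put $\delta=\dim T_G$. Weights $x$ define
$$r_b=\sum_v x_{bv}e_v,\qquad \rho=\bigwedge_b r_b .$$
The coefficients of $e_{V^\circ}\wedge e_I$ in $\rho$ are sums over matchings. When not all zero, they are the Plücker coordinates of
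$$U(x)=\operatorname{span}(r_b)\cap\mathbb C^n\in\mathrm{Gr}(u,n),$$
and every point of $G$ defines a vector in $\mathbb C^n/U(x)$. Contracting a bivalent relation between two internal points changes neither $T_G$ nor $U$.

Call $G$ *clean* if the following hold:

* each boundary point is adjacent to a relation, its *leg*, which has at most one other neighbour, an internal point;
* all other relations have degree at least three;
* every internal point of degree one is adjacent to a leg;
* every component meets the boundary.

We use these standard facts.

* **(N1)** [Po, PSW, KLS, Sp] There are *Kasteleyn signs* on the edges for which all matchings contribute with the same sign. Weights with these signs map onto a positroid cell, whose closure is the nonnegative part of the corresponding positroid variety. The map extends to a neighbourhood of the nonnegative part of the toric variety of the matching polytope. The toric divisors have the form $x_e=0$. If $G$ is reduced, every facet of its cell is the cell of some $G\setminus e$.
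* **(N2)** [Po, §§12–13; MS] If $G$ is clean and $x\mapsto U(x)$ is generically finite, then $G$ is reduced and $U$ is defined on all of $T_G$. Apart from components with a single boundary point, the strands are simple arcs between boundary points and visit each vertex at most once. No two strands pass through two common crossings in the same order. For each strand, some matching contains every second edge along it. (Take the downstream-wedge matching [MS, §5] of a boundary face at the end of the strand.)

For $u\le k$, define
$$B_G=\{(x,Y): U(x)Z\subset Y\},$$
with $x$ in the open set where $U(x)$ is defined and $Z$ is injective on it. This is a Grassmann bundle, and a rational variety of dimension $\delta+4(k-u)$.

Call $G$ *finite* if $(x,Y)\mapsto Y$ is generically finite. In that case, let $X_G$ be the normalization of the closure of the image in the function field of $B_G$. The morphism $B_G\to X_G$ is birational.

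If $G$ is finite, then $x\mapsto U(x)$ is generically finite. Hence $G$ has no double edges, and:

* **(F1)** An edge used by no matching lies on no cycle and on no path between boundary points.
* **(F2)** A part of $G$ without boundary points, attached to the rest at one vertex at most, is a forest.

For (F2), note that such a part contributes a common factor to all Plücker coordinates.

## 3. Two lemmas on networks

*Polygons* in $G$ are closed discs that meet $G$ and one another only in finitely many internal points on their boundaries, called their vertices. Polygon $a$ has $n_a$ vertices, numbered clockwise. (Gluing networks into such discs also appears in [EPSTW].)

**Lemma 1 (signs).** *Fix a parity for each polygon. There are signs on the edges of $G$, and signed basis vectors $w_{a,1},\dots,w_{a,n_a}$ for the vertices of each polygon, with the following property. Suppose $x$ has these signs and each $J_a\subset[n_a]$ has size of the prescribed parity. Then, after fixing the overall sign of $\rho$, the coefficient of $e_{V^\circ}\wedge e_I$ in*
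$$\rho\wedge w_{1,J_1}\wedge w_{2,J_2}\wedge\cdots$$
*is a polynomial in the $|x_e|$ with nonnegative coefficients.*

*Proof.* This is a variant of Kasteleyn's theorem; compare [Sp]. Attach the vertices of each polygon through new bivalent relations, so that the polygons become disjoint. On the sphere, regard the exterior as one more polygon.

Redraw the picture in the plane, preserving orientation, so that each polygon lies just below a horizontal segment carrying its vertices. Arrange that no other vertex lies in the vertical strip through that segment. Order all vertices from left to right and give them anticommuting variables $\theta_v$. Draw a vertical ray upward from each vertex.

Give an arc with endpoints $v<v'$ the element $\pm\theta_v\theta_{v'}$, with sign determined by the parity of its crossings with the rays of other vertices. The endpoints of two disjoint arcs interlace exactly when the arcs cross each other's rays an odd number of times in total. Hence every noncrossing perfect matching by arcs has the same product.

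Each term of our coefficient is a matching of the vertices outside the $J_a$ and $I^c$. Complete it by pairing consecutive unused vertices inside each polygon. If the parity is odd, first add one auxiliary vertex at the end of the segment. The added arcs cross no rays.

The boundary points occur in decreasing order along their segment. For $|I|$ of fixed parity,
$$\theta_I\,\theta_{I^c}^{\rm decreasing}=\pm(-1)^{\sum_{i\in I}i}\,\theta_{[n]}$$
with a constant sign. Absorbing $(-1)^i$ into the edge at $i$ finishes the proof. ∎

We call these $x$ the *chamber* of the given parities. It is a contractible component of $T_G(\mathbb R)$.

Regard $C_a\in\mathrm{Gr}_{\ge0}(j_a,n_a)$ as a space of combinations of the $w_{a,s}$. If the $j_a$ have the prescribed parities, Lemma 1 shows that $U+\sum_a C_a$ is totally nonnegative whenever the sum is direct. Thus filling the polygons with Kasteleyn-signed networks gives Kasteleyn signs on the whole.

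On a finite network, Kasteleyn signs are unique up to gauge, by (F1). Our signs are therefore compatible with the fillings, deletions and contractions below.

**Lemma 2 (independence).** *Let $G$ be clean and finite. For generic $x$, the internal points around any face $f$ of the graph $G$ give independent vectors in $\mathbb C^n/U(x)$.*

*Proof.* We attach a linear functional to each strand, an idea from [AGPR]. A component with one boundary point contributes either nothing or a free coordinate vector, so we ignore such components.

Draw strands with the points they visit on their right and the relations on their left. Let $w$ be a point of $f$, and let $\gamma$ be the strand that turns around $w$ inside $f$. The rest of $f$ lies to the left of $\gamma$.

*The strand $\gamma$ visits no other internal point of $f$.* At such a point it would also turn inside $f$. Take two successive such turns, at $w_1$ and $w_2$. The segment of $\gamma$ between them, closed up through $f$, bounds a disc on the left of $\gamma$.

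Suppose the boundary of $f$ has another point inside this disc. The strand turning around that point in $f$ moves along $f$ in the same direction as $\gamma$. Being simple, it enters the disc at an earlier point of $\gamma$ than it leaves. This contradicts (N2).

So the boundary of $f$ runs $w_1,b,w_2$, and $\gamma$ traverses both edges. Since $\gamma$ visits $b$ only once, $b$ is bivalent. This contradicts cleanness.

*Construction of the functional.* Define a function $h$ on points as follows. Put $h=0$ to the left of $\gamma$. Each relation visited by $\gamma$ then has two remaining terms, so these relations have a solution that is nonzero at every visited point. The matching in (N2) matches the relations to the right of $\gamma$ with unvisited points on the right. For generic $x$ we can therefore solve those relations too.

The resulting functional on $\mathbb C^n/U(x)$ is nonzero on $w$ and zero on the other internal points of $f$. ∎

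Lemmas 1 and 2 and (Z) give, for clean finite $G$ and generic $x$:

* **(†)** Any $j\le k+4-u$ vertices of a polygon have independent images in $\mathbb C^{k+4}/U(x)Z$.

## 4. States and pieces

A *state* is a clean finite network with a collection of polygons, each having at least five vertices. An *index* is a tuple $\kappa=(k_a)$ with
$$0\le k_a\le n_a-4,\qquad \sum_a k_a=k-u.$$
A state is *live* if it has an index. Given an index, we use the signs and chamber of Lemma 1 for the parities of the $k_a$.

**Lemma 3 (filling).** *Fix an index.*

1. *Fill some of the polygons with reduced leafless networks of BCFW cells of $\mathrm{Gr}_{\ge0}(k_a,n_a)$, and contract the bivalent relations that are not legs. The resulting network $G^*$, with the unfilled polygons, is a state. The map $B_{G^*}\dashrightarrow B_G$ is birational.*
2. *Fix $a$. Let $x$ lie in the chamber, and for $b\ne a$ let $C_b$ lie in a BCFW cell or in the top cell. Then $V_a=U+\sum_{b\ne a}C_b$ has dimension $k-k_a$. The images of the $w_{a,s}$ in $\mathbb R^{k+4}/V_aZ$ form a positive $n_a\times(k_a+4)$ matrix $Z^{(a)}$.*

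*Proof.* (1) By induction it suffices to fill one polygon $a$. The two incidence varieties have the same dimension.

Take $x$ in the chamber for polygon $a$ alone. Let $Z'$ consist of the first $u+k_a+4$ columns of $Z$. By Lemmas 1 and 2, the vertices of $a$ form a positive matrix modulo $UZ'$. Choose $C_a$ in the BCFW cell, and let $Y$ be the preimage in $\mathbb R^{k+4}$ of $(U+C_a)Z'$.

The formulas of (A2) are defined at this point of $B_{G^*}$. They recover $C_a$ from $z$ on a Zariski-dense set of pairs with $C_az=0$, and hence wherever they are defined. So they give a rational inverse, and $G^*$ is finite. It is clean by construction. By (†), the contractions identify no two vertices of an unfilled polygon.

(2) Fill every polygon except $a$ and apply Lemma 2. This shows that $V_a\wedge w_{a,J}\neq0$ generically, for each $J$ of size $k_a+4$. By Lemma 1, its coordinates are polynomials with nonnegative coefficients in the $|x_e|$ and the Plücker coordinates of the $C_b$. It is therefore nonzero and nonnegative at all the stated points. Apply (Z). ∎

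The *piece* of index $\kappa$ is
$$S_\kappa=\Big\{\big(x,\ (U+\textstyle\sum_aC_a)Z\big): x\text{ in the chamber},\ C_a\in\mathrm{Gr}_{>0}(k_a,n_a)\Big\}.$$
Let $\bar S_\kappa$ be the closure of its image in $X_G(\mathbb R)$, and put
$$X_{G,\ge0}=\bigcup_\kappa\bar S_\kappa .$$
On $S_\kappa$ we have $Y/V_aZ=C_aZ^{(a)}$. Hence each chord determinant $\langle F\rangle$ of each polygon has a constant nonzero sign there.

**Lemma 4.**

1. *$\bar S_\kappa$ is the union of the closed images of the positive weights of the networks $H$ obtained by filling all polygons with BCFW cells.*
2. *Pieces with different indices are disjoint in $B_G$.*

*Proof.* (1) One inclusion follows from continuity. For the other, take a generic point of $S_\kappa$. Applying (A1) to $Z^{(a)}$ gives, for each $a$, a point $C_a'$ of a BCFW cell with $C'_aZ\subset Y$. By Lemma 3, the sum $U+\sum_a C'_a$ is direct, so it maps onto $Y$.

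(2) Suppose $(x,Y)\in S_\kappa\cap S_{\kappa'}$, and choose $a$ with $k_a'>k_a$. The two systems of signed vertices satisfy $w'_{a,s}=\lambda_sw_{a,s}$ for nonzero real $\lambda_s$.

Represent $Y$ with positive first Plücker coordinate. By Lemmas 1 and 3 and (Z), the first coordinate of
$$Y\wedge w_{a,s}Z\wedge w_{a,s+1}Z$$
is positive for $1\le s<n_a$. The same holds for $w'$. Thus all $\lambda_s$ have the same sign.

It follows that $C'_a$ is totally positive in the basis $w_{a,s}$ as well. It contains a totally positive subspace of dimension $k_a+1$, on which $Z^{(a)}$ is injective. But $C'_aZ^{(a)}$ lies in $Y/V_aZ$, which has dimension $k_a$. This is a contradiction. ∎

Let $N_\kappa\subset B_G(\mathbb R)$ be the set where $x$ lies in the chamber and the first Plücker coordinate of $Y$ is nonzero. It is an affine bundle over the chamber, so it is connected and orientable, and it contains $S_\kappa$. Call an orientation of the pieces *standard* if on each $S_\kappa$ it is restricted from an orientation of $N_\kappa$.

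## 5. The boundary of a state

There are two moves on a state. After either move, discard polygons with fewer than five vertices. In an index, a discarded polygon counts as having $k_a=0$.

**Chord move.** Let $F=\{s,s+1,t,t+1\}$ be a chord of polygon $a$. Add a point $w$ and two trivalent relations, with neighbours $(w_s,w_{s+1},w)$ and $(w_t,w_{t+1},w)$. Replace $a$ by
$$L=(w,w_{s+1},\dots,w_t),\qquad R=(w,w_{t+1},\dots,w_s).$$
This raises $u$ by $1$ and $\delta$ by $3$.

**Deletion move.** Delete an edge $e=(b,v)$ not incident to a boundary point. If $b$ is now bivalent, contract it.

We call the result a *child* if it is a finite network. Its dimension is one less than that of the original state.

*A child is a state.* This is clear for the chord move. After a deletion, the only possible new leaf other than a leg is $v$. Suppose $v$ is a leaf attached to a relation $b'$ that is not a leg. Then the other edges of $b'$, of which there are at least two, are unused. By (F1) and (F2), one of them leads to a tree without boundary points. A leaf of that tree contradicts the cleanness of $G$. Components missing the boundary are excluded in the same way.

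Suppose the contraction identifies two vertices of one polygon. By (F2), the closed curve through $b$ and that polygon encloses no other vertex. So the two vertices are adjacent in the polygon, and we merge them.

An index of a child determines a *parent index*. For a deletion the numbers are unchanged. For a chord move, put $k_a=k_L+k_R+1$. The bound $k_a\le n_a-4$ follows from $n_L+n_R=n_a+2$, $n_L,n_R\ge3$ and $n_a\ge5$.

**Proposition 5.** *Take a live state of dimension $d>0$ with a standard orientation. The orientation extends continuously over the interior of $X_{G,\ge0}$. The codimension-one faces are exactly the pairs $(X_{G'},X_{G',\ge0})$ of its live children, and their induced orientations are standard.*

*Proof.* We may ignore subsets of $X_G$ of dimension at most $d-2$. We repeatedly use that a birational morphism between normal varieties is an isomorphism near the generic point of any divisor that it does not contract.

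**Step 1: children define distinct divisors.**

By (†), the locus $\langle F\rangle=0$ in $B_G$ is generically a bundle of Schubert divisors. At its generic point, the four vectors satisfy a unique relation, with all coefficients nonzero. Recording that relation identifies the locus birationally with $B_{G'}$ for the chord move. For a deletion, $B_{G'}$ is the divisor $x_e=0$ obtained by allowing $x_e$ to vanish.

In both cases, finiteness of $G'$ says that the divisor is not contracted. It therefore gives a divisor on $X_G$ with normalization $X_{G'}$.

Different chords of one polygon give different divisors, by (†) applied to five vertices. Chords of different polygons give different divisors, by (†) applied to the child. Chord divisors dominate $T_G$, while deletion divisors do not.

Finally, suppose that deleting $e$ and deleting $e'\ne e$ give the same divisor. Then scaling $x_e$ and scaling $x_{e'}$ differ by gauge. So $e$ and $e'$ are the only edges leaving some set of non-boundary vertices, and their ends in that set have opposite types. By (F2) for $G\setminus e$ and the cleanness of $G$, the set is a path of bivalent vertices. It contains a relation, which must be a leg. Then $e$ or $e'$ is incident to a boundary point, a contradiction.

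**Step 2: the boundary of one piece.**

By Lemma 4(1) and (N1), it suffices to examine the non-contracted toric divisors $x_e=0$ of each complete filling $H$.

We may assume that $e$ is not incident to a boundary point. If it is, its leg is matched to its internal neighbour throughout that facet of the matching polytope. Any other used edge at this neighbour then defines the same facet.

*Case 1: $e$ belongs to $G$.* The relations of $G\setminus e$ are independent, because $H\setminus e$ has a matching. If $G\setminus e$ had no matching, their span would meet $\mathbb C^n$ in dimension at least $u+1$. The image of the divisor would then have dimension at most $\delta+4(k-u-1)<d-1$. So $G\setminus e$ is a network, and by dimension it is finite.

Let $n'_a$ be the number of vertices of polygon $a$ after contraction. The image of the divisor has dimension at most
$$(\delta-1)+k_a(n_a'-k_a)+4(k-u-k_a).\tag{1}$$
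This is less than $d-1$ if $k_a>0$ and $n'_a<k_a+4$. Hence $\kappa$ is an index of the child, and our points lie in the closure of its piece.

*Case 2: $e$ belongs to the filling of polygon $a$.* Now $x$ is in the chamber, $C_a\ge0$, and the other $C_b$ lie in their BCFW cells. Thus $Z^{(a)}$ is positive.

Suppose first that no chord determinant of $a$ vanishes. The weights of $H$ are local coordinates on $B_G$ at our generic point. Nearby points therefore still have $C_b$ in the same cells for $b\ne a$. By (A4) for $Z^{(a)}$, they all lie in $\bar S_\kappa$. So our point is interior to $\bar S_\kappa$ and lies in $N_\kappa$.

Otherwise some $\langle F\rangle$ vanishes, and the corresponding chord move gives a child. By Cauchy–Binet, $C_a$ contains a vector $q$ supported on $F$. Generically $q$ is unique up to scale and has four nonzero entries.

The columns outside $F$ form two intervals $I_L$ and $I_R$, of total rank $k_a-1$. Choose a basis $J$ among them. For $j\in J$ and $l\notin J$ in different intervals, the Plücker coordinates of $C_a$ satisfy
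$$p_{J-j+s+t}\,p_{J+l}=p_{J+s}\,p_{J-j+t+l}+p_{J+t}\,p_{J-j+s+l}.$$
The left side is zero, all terms are nonnegative, and $p_{J+s},p_{J+t}>0$. Thus column $l$, expanded in the basis $J$, does not involve column $j$. So the ranks $k_L,k_R$ of the two intervals add up to $k_a-1$, and
$$C_a=\langle q\rangle+C_L+C_R,$$
where $C_L$ and $C_R$ have dimensions $k_L$ and $k_R$ and are supported on the two new polygons.

Hence $C_a$ lies in the positroid variety of the network consisting of the chord and top cells in $L$ and $R$. By (N1), it is a limit of positive points of that network. The count (1), applied to the child and to $L$ and $R$, shows that $(k_L,k_R)$ and the other $k_b$ form an index. Our points lie in the closure of that child piece.

**Step 3: no overlap or cancellation.**

Every filling of a child is a filling of the parent, or a limit of such as $x_e\to0$. So every child piece lies in the closure of its parent piece.

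Each $\bar S_\kappa$ lies locally on one side of the divisor of a child, because $x_e$, respectively $\langle F\rangle$, has constant sign on $S_\kappa$. By Steps 1 and 2, it meets this divisor exactly in the child pieces whose parent index is $\kappa$. These pieces are disjoint for different child indices, by Lemma 4(2).

Thus a generic point of a child piece is approached by exactly one piece, from exactly one side. This proves the description of the faces.

Step 2 and Lemma 4(2) also show that the generic point of any hypersurface in the interior of $X_{G,\ge0}$ is interior to a single $\bar S_\kappa$ and lies in $N_\kappa$. The orientation is continuous there. An orientation of a manifold extends across semialgebraic subsets of codimension at least two, so it extends over the whole interior.

**Step 4: induced orientations.**

Let $\kappa'$ be a child index with parent $\kappa$. For a deletion, $N_{\kappa'}$ is the boundary $x_e=0$ of $N_\kappa$ and inherits an orientation.

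For a chord move, $N_{\kappa'}$ maps by a local diffeomorphism to the smooth boundary of $\{\pm\langle F\rangle>0\}\subset N_\kappa$, except where the four vectors have rank at most two. That exceptional set has codimension at least two in $N_{\kappa'}$.

In both cases the induced orientation is restricted from $N_{\kappa'}$. ∎

## 6. Proof of Theorem A

**Part 1.** Let $G_0$ join each boundary point $i$ by a leg to an internal point $i'$, and take the single polygon $(1',\dots,n')$. This state gives the amplituhedron with a standard orientation. By Proposition 5, the faces are exactly the pairs $(X_G,X_{G,\ge0})$ obtained by repeatedly passing to live children. They are rational and consistently oriented.

**Part 2.** We use Poincaré duality, following an idea of Brown and Dupont [BD]. Say that a top form $\omega$ *represents* an oriented region $S$ of dimension $d$ if the following holds on some smooth Zariski-open set $V$ avoiding $\partial S$:

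* $\omega$ is logarithmic on a normal-crossing compactification of $V$;
* $(2\pi i)^{-d}[\omega]$ is Poincaré dual to $[S\cap V]\in H^{BM}_d(V)$.

We use the usual compatible sign conventions for duality, residues and boundaries. Logarithmic forms inject into cohomology [De, 3.2.13–14], so a representing form is unique.

The form $\bigwedge d\log t_i$ represents the positive orthant in a torus. By (A1) and (A2), the amplituhedron is, on a Zariski-open set, a disjoint union of birational images of orthants. Hence $\Omega$ represents it.

A logarithmic form has at most a simple pole along any divisor, and its residue is logarithmic. Under Poincaré duality, the residue map is the Borel–Moore boundary map. By induction, $\Omega_X$ represents $X_{\ge0}$ for every face.

Along a divisor that is not a boundary divisor, the Borel–Moore boundary vanishes, by Part 1. The residue is therefore zero, and there is no pole. A zero-dimensional face is one oriented point, so its form is $\pm1$.

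**Part 3.** By induction on dimension, it suffices to show that every face of dimension $d>0$ has a boundary divisor.

We impose the following genericity condition. For every positroid variety $\Pi\subset\mathrm{Gr}(u,n)$ with $u\le k$, the locus
$$\{(U,Y):U\in\Pi,\ UZ\subset Y,\ Z\text{ not injective on }U\}$$
has dimension less than $\dim\Pi+4(k-u)$. This holds for generic $Z$: the triples $(U,Y,Z)$ with $UZ\subset Y$ form a vector bundle over $\Pi\times\mathrm{Gr}(k,k+4)$, and non-injectivity is a proper closed condition on it.

Choose an index $\kappa$. Fill each polygon having $k_a=n_a-4$ with its unique BCFW cell, which is the top cell. By Lemma 3, we get a state $G^*$ with the same variety $X$ and the same closed piece $\bar S_\kappa$. Every remaining polygon satisfies $k_a\le n_a-5$.

If $\delta(G^*)=0$, then $X$ is a Grassmannian. The compact set $X_{\ge0}$ lies in an affine chart, so it has a boundary divisor.

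Otherwise the open positroid variety of $G^*$ has a nonconstant unit, namely a ratio of two Grassmann-necklace minors. As a rational function on $X$, this unit has a zero along some divisor. The centre of that divisor on the closure of $B_{G^*}$ has dimension $d-1$ and lies over a facet of the positroid variety. By genericity and (N1), it is the closure of $B_{G^*\setminus e}$ for some $e$. As in Step 2, we may take $e$ not incident to a boundary point.

Thus $G^*\setminus e$ gives a child. Each polygon loses at most one vertex, so the remaining $k_a$ form an index of this child. By Step 3, the boundary of $\bar S_\kappa$ has dimension $d-1$. By Step 2, the original state has a live child. ∎

## 7. Proof of Theorem B

The construction uses the four-mass box [ABCGPT] and the device of hiding pairs of particles [AT].

### Hiding lines

Let $n=2r$ with $r\ge3$, and view the pairs $(z_{2i-1},z_{2i})$ as $r$ lines in $\mathbb P^3$. Choose a noncrossing tree on these lines and put $k=r-1$.

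Starting from $G_0$, make one chord move for each edge of the tree, imposing that the two lines meet. Each polygon being split has at least five vertices, since both parts can be triangles only if $r=2$. At the end, $u=k$.

On each line, the relations now triangulate a polygon $(p,w_1,\dots,w_j,p')$. Here $p,p'$ are attached to the legs and the $w_i$ are the intersection points.

We *hide* $p$ by two deletion moves. First, in the relation containing $p$ and $w_1$, delete the edge to the third point, so that $p$ merges with $w_1$. Then delete the edge from the merged point to its leg. The corresponding $z_i$ becomes zero, but the line remains in the network. We hide $p'$ in the same way.

We use two examples, with lines listed clockwise.

* **Example 1.** The lines are $M,\ell_1,\dots,\ell_4$, and $M$ is joined to each $\ell_i$. Hide both points of $M$. Here $(n,k)=(10,4)$.
* **Example 2.** The lines are $L,\ell,\ell'$, followed by five blocks $M_j,\ell_{j1},\ell_{j2},\ell_{j3}$. Join $L$ to $\ell,\ell',M_1,\dots,M_5$, and join $M_j$ to the three lines in its block. Hide both points of every $M_j$ and the second point of $L$. Here $(n,k)=(46,22)$.

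### The resulting varieties are faces

We check this for Example 2. Example 1 is a simpler instance of the same argument.

The relations of the final network can be solved in triangular order. The points where $L$ meets $\ell$ and $\ell'$ are consecutive, and they determine all points on $L$. The points where $M_j$ meets $L$ and $\ell_{j3}$ are consecutive, and they determine all points on $M_j$. The relations on $\ell_{j1}$ and $\ell_{j2}$ then each determine one boundary vector. Hence $U(x)$ is defined for all nonzero weights, and all the networks in the sequence have matchings.

Now take generic $z_i$, subject to the eleven hidden ones being zero. Then $L$ must be the unique line through $z_1$ meeting $\ell$ and $\ell'$. Each $M_j$ must be one of the two transversals to $L,\ell_{j1},\ell_{j2},\ell_{j3}$. For each choice the intersection points on every line are distinct, and they determine nonzero weights up to gauge.

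So $(x,z)\mapsto z$ is generically finite on the irreducible variety of pairs with $U(x)z=0$. Therefore the final network is finite for generic $Z$.

The nondegeneracy conditions just used are open, and each stage lies in the closure of the preceding one. At every earlier stage, $z$ therefore also determines the lines, and hence the weights, up to finitely many choices. So all the networks are finite. The final state has $u=k$ and is live, and its ancestors are then live too.

By Proposition 5, the final variety $X$ is a face. It has dimension $66-22=44$. It is a finite cover of the Grassmannian $\mathrm{Gr}(11,15)$ of those $Y$ containing the eleven hidden rows of $Z$.

**Part 1.** In Example 1 the final face has degree two over $\mathrm{Gr}(2,6)$, corresponding to the two transversals. If all iterated boundaries were normal, every face would be a subvariety of the ambient Grassmannian. Hence one of them is not normal.

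### A holomorphic form

**Part 2.** In Example 2, the line $L$ has Plücker vector
$$y=z_1\wedge\big(\langle z_1z_4z_5z_6\rangle z_3-\langle z_1z_3z_5z_6\rangle z_4\big).$$
This has degree $6$ in the $z_i$. It vanishes only if one of the planes $z_1\wedge\ell$ and $z_1\wedge\ell'$ degenerates, or if the two coincide. These conditions have codimension at least two.

Let $\Delta_j$ be the Gram determinant of $y,\ell_{j1},\ell_{j2},\ell_{j3}$ for the Plücker pairing. It has degree $2(6+2+2+2)=24$ in the $z_i$, so it is a section of $\mathcal O(6)$ on $\mathrm{Gr}(11,15)$. It is the discriminant of the two transversals. Since $M_j$ is a rational function on $X$ and $X$ is normal, $\sqrt{\Delta_j}$ is a regular section of $\mathcal O_X(3)$.

*The polynomial $\Delta_j$ is irreducible.* Its eleven vectors are independent variables on $\mathrm{Hom}(\mathbb C^{15},\mathbb C^4)$, because $Z$ is positive. Write $\ell_{j3}=v\wedge v'$. As a quadric in $v$, the polynomial $\Delta_j$ defines the tangent cone from $v'$ to the quadric surface through $L,\ell_{j1},\ell_{j2}$. This cone generically has rank three.

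So exactly one irreducible factor of $\Delta_j$ involves $v$, and it has multiplicity one. This factor involves all six vectors of $\ell_{j1},\ell_{j2},\ell_{j3}$. By symmetry, any other factor depends only on $z_1,z_3,\dots,z_6$. Such a factor can vanish only where $y=0$, which has codimension at least two. It is therefore constant.

For generic $Z$, the five prime divisors $\Delta_j=0$ are distinct. The canonical bundle $K$ of $\mathrm{Gr}(11,15)$ is $\mathcal O(-15)$. Let $\mathrm{vol}$ be a nowhere-vanishing section of $K\otimes\mathcal O(15)$. Then
$$\eta=\frac{\mathrm{vol}}{\sqrt{\Delta_1}\sqrt{\Delta_2}\sqrt{\Delta_3}\sqrt{\Delta_4}\sqrt{\Delta_5}}$$
is a nonzero rational top form on $X$.

Since $X\to\mathrm{Gr}(11,15)$ is finite, a polar divisor of $\eta$ would dominate some $\{\Delta_j=0\}$. At the generic point of that divisor, $t=\Delta_j$ is a local coordinate and the other $\Delta_i$ are units. But $dt/\sqrt t=2\,d\sqrt t$ is regular. Hence $\eta$ has no polar divisor and is regular on $X_{\rm reg}$.

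The forms $\Omega_X+c\eta$ all have the same poles and the same residues, so (U) fails. ∎
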